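\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,a4}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\La}{\Lambda}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\tr}{^{\mathsf t}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill\rule{3mm}{3mm}\medskip}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}

\begin{document}
\title{Nowhere analytic surface tension for uniformly convex gradient spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\parbox{11.8cm}{\small {\bf Abstract.}
In every dimension $d\ge2$, the surface tension of the $\nabla\phi$ model with a generic smooth, even, uniformly convex potential is nowhere real analytic. On no open set does it belong to a Gevrey class of order less than $3/2$. We also give an explicit one-parameter family of nearly Gaussian potentials, almost all of which have a $C^\infty$, nowhere analytic surface tension. The proof rests on a positive result that needs no mass, no small parameter and no analyticity of the potential: for uniformly convex Gevrey potentials, at fixed tilt, the summed truncated correlations of Gevrey observables grow at most like $C^nn!$.}
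\end{center}

\tableofcontents

\section{Introduction}

Fix a dimension $d\ge2$. For $N$ a power of two let $\La_N=(\Z/N\Z)^d$. Each site carries a real spin $\phi(x)$, with $\phi(0)=0$, and we write $\nabla_i\phi(x)=\phi(x+e_i)-\phi(x)$. The gradient model with potential $V$ and tilt $p\in\R^d$ has partition function
\[
Z_N(V,p)=\int\exp\Big(-\sum_{x\in\La_N}\sum_{i=1}^dV(p_i+\nabla_i\phi(x))\Big)\prod_{x\ne0}d\phi(x)\ .
\]
Its {\it surface tension} $\sigma(V,p)$ is the limit of $\sigma_N(V,p)=-N^{-d}\log Z_N(V,p)$. Given $0<c_-<c_+$ and $2\le j\le\infty$, let $\mathcal V^j$ be the set of potentials with the following standard properties.
\begin{itemize}
\item $V:\R\to\R$ is even and of class $C^j$.
\item $c_-\le V''\le c_+$.
\end{itemize}
With locally uniform convergence of the derivatives up to order $j$, this is a complete metric space.

The derivatives of $\sigma$ in $p$ are the zero-momentum vertex functions of the field $\nabla\phi$. We ask whether, on some open set of tilts, they exist and satisfy
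\begin{equation}\label{gevrey}
|\partial_{p_1}^n\sigma(V,p)|\le K^{n+1}\,n!^{\nu}\qquad\text{for all }n\ge0\ .
\end{equation}
Real analyticity would give this with $\nu=1$. In one dimension $\sigma$ is analytic for every $V\in\mathcal V^2$, being the Legendre transform of a log-Laplace transform. Our main result is that the opposite is typical when $d\ge2$.

\begin{Theorem}\label{generic}
For all $V$ in a dense $G_\delta$ subset of $\mathcal V^j$, the bound (\ref{gevrey}) fails on every nonempty open set of tilts, for every $K$ and every $\nu<3/2$. In particular $\sigma(V,\cdot)$ is nowhere real analytic.
\end{Theorem}

\begin{Theorem}\label{explicit}
Let $\omega_j=2^{8^j}$ and consider the uniformly convex potentials
\[
V_t(\xi)=\frac{\xi^2}2-t\sum_{j\ge1}e^{-\sqrt{\omega_j}}\cos(\omega_j\xi)\ ,\qquad 0\le t\le1\ .
\]
Then $\sigma(V_t,\cdot)$ is $C^\infty$ for every $t$, and nowhere real analytic for Lebesgue almost every $t$.
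\end{Theorem}

Both theorems are deduced from a clustering bound which says that, {\it at fixed tilt}, the free energy is analytic in the potential. For $s\ge1$ and $r>0$, let $\cG_{s,r}$ be the Banach algebra of complex functions, on $\R^d$ or on $\R$, with
\[
\|f\|_{s,r}=\sum_n\frac{r^{|n|}}{n!^s}\sup|\partial^nf|<\infty\ ,
\]
where $n$ runs over multi-indices. For a function $\sV$ on $\R^d$ put
\[
\cZ_N(\sV)=\int e^{-\sum_x\sV(\nabla\phi(x))}\prod_{x\neq0}d\phi(x)\ .
\]
We write $\langle\cdot,\ldots,\cdot\rangle^{\rm T}$ for the truncated correlations of the corresponding Gibbs measure.

\begin{Theorem}\label{cluster}
Let $\sV$ be real, with $c_-\le D^2\sV\le c_+$ and $\|\partial_a\partial_b\sV\|_{s,r}\le K$ for all $a,b$. There is $\rho=\rho(d,c_\pm,s,r,K)>0$ such that $\cZ_N(\sV+f)\ne0$ for every $N$ and every complex $f$ with $\|f\|_{s,r}\le\rho$. Moreover
\begin{equation}\label{logbound}
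\Big|N^{-d}\log\frac{\cZ_N(\sV+f)}{\cZ_N(\sV)}\Big|\le2\rho\qquad\text{if }\|f\|_{s,r}\le\rho/2\ ,
\end{equation}
and for all $n\ge1$
\begin{equation}\label{cumbound}
\Big|\sum_{x_2,\ldots,x_n}\langle f_1(\nabla\phi(0)),f_2(\nabla\phi(x_2)),\ldots,f_n(\nabla\phi(x_n))\rangle^{\rm T}\Big|
\le2\rho\Big(\frac{2e}\rho\Big)^nn!\prod_{i=1}^n\|f_i\|_{s,r}\ .
\end{equation}
\end{Theorem}

\begin{Remark}
The absolute value in (\ref{cumbound}) cannot be moved inside the sum, since already the Gaussian covariance of $\nabla\phi$ is not absolutely summable. Also, the potentials in Theorem \ref{explicit} have to be irregular. If $V-\xi^2/2$ is bounded and holomorphic in a strip, a small complex change of tilt is one of the perturbations $f$ allowed in Theorem \ref{cluster}, up to a null Lagrangian and a constant, and then $\sigma$ is analytic.
\end{Remark}

Bounds of order $n!$ on truncated correlations are the quantitative form of analyticity \cite{DIS}. Abdesselam, Procacci and Scoppola \cite{APS} proved them for a massive quartic spin system in four regimes, each with a small parameter. They noted that the convexity methods of Helffer and Sj\"ostrand \cite{HS}, which need no such parameter, had not reached the higher truncated correlations. This raises the question whether uniform convexity in itself forces $n!$ growth. The gradient model is the natural test, since convexity is its main tool \cite{FS,NS} and it has no mass. Theorems \ref{generic} and \ref{cluster} show that the answer is yes for the couplings and no for the field.

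The regularity of $\sigma$ has been studied since the work of Funaki and Spohn \cite{FS}. Armstrong and Wu \cite{AW} proved $\sigma\in C^{2,\beta}$ when $V''$ is H\"older continuous. Armstrong and Dario \cite{AD} proved $\sigma\in C^2$ for $V\in C^{1,1}$, so that thermal noise can make $\sigma$ more regular than $V$. Sheffield \cite[\S10.1.1]{Sh} conjectured that $\sigma$ is smooth with no regularity assumption on $V$. Theorem \ref{generic} sets a limit to this smoothing: ``smooth'' cannot be replaced by ``analytic'', even for $C^\infty$ potentials. See \cite{BCS} for a recent account of the subject.

The closest precedents for Theorem \ref{cluster} are perturbative. Analyticity in the activity of the dilute dipole gas is due to Gaw\c edzki and Kupiainen \cite{GK} and to Brydges and Yau \cite{BY}. Adams, Buchholz, Koteck\'y and M\"uller \cite{ABKM} control finitely many derivatives for a large class of real perturbations of a Gaussian.

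The singularities we find differ from the familiar weak ones. They involve no phase coexistence \cite{Is}, no quenched disorder \cite{Gr} and no long-range many-body interaction \cite{DM}. They are produced by long chains of dipoles, and the mechanism resembles the heuristic argument of Buchel and Sethna \cite{BuS} that cracks make the series of nonlinear elasticity diverge. We do not know whether the exponent $3/2$ is optimal, and our method does not decide the question for an individual $t>0$ in Theorem \ref{explicit}.

The proof has three parts. In \S\ref{near} we give a short renormalization group argument for complex Gevrey perturbations of a massless Gaussian field. It follows the general scheme of \cite{BY,ABKM}, with seminorms adapted from \cite{BS}. Band-limited filters replace the finite range decomposition, so that the simplest large field regulator is reproduced at each step. In \S\ref{convex} we reach this regime from an arbitrary uniformly convex Gevrey potential in one large step. We differentiate the Langevin dynamics, as in \cite{AD}, and use a form of Meyers' estimate \cite{Me}. In \S\ref{loss} we use analyticity in the couplings to carry a lower bound, proved at the Gaussian point in \S\ref{chains}, to non-Gaussian potentials.

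As for notation, $C$ and $c$ denote positive constants that may change from line to line and never depend on the volume. Distances are taken on the torus, and $|x|_+=1+|x|$. The Euclidean norm of a field is $\|\cdot\|$, and $(\cdot,\cdot)$ is the associated bilinear form. For a matrix, $|\cdot|$ is the sum of the moduli of its entries. We write $\eta1_S$ for the field equal to $\eta$ on $S$ and to zero elsewhere.

\section{Preliminaries}

\subsection{Basic properties of the model}

The thermodynamic limit is classical \cite{FS}. We need it with a rate.

\begin{Lemma}\label{limit}
If $c_-\le V''\le c_+$, then $\sigma$ exists, equals the limit with Dirichlet boundary conditions, and $|\sigma_N-\sigma|\le C(d,c_\pm)/N$. In particular $\sigma(\cdot,p)$ is continuous on $\mathcal V^j$.
\end{Lemma}

\pf For $N'\in\{N,N/2\}$, let $\Sigma$ be the connected set of sites with a coordinate divisible by $N'$. Let $Z_{N,N'}$ be the partition function with $\phi=0$ on $\Sigma$. Then $Z_{N,N'}/Z_N=\varrho(0)$, where $\varrho$ is the joint density of the $n\le CN^{d-1}$ spins in $\Sigma\setminus\{0\}$.

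Given the other spins, these have a density $e^{-\Psi}$ with $D^2\Psi\le4dc_+$. Hence $\varrho\le C^n$. In the other direction, $\varrho$ is log-concave by Pr\'ekopa's theorem and centred by translation invariance, so Jensen's inequality gives $\log\varrho(0)\ge\int\varrho\log\varrho$. This is at least $-Cn$, because the increments of $\phi$ along a spanning tree of $\Sigma$ have variance at most $1/c_-$ by the Brascamp--Lieb inequality \cite{BL}.

Since $Z_{2N,N}=(Z_{N,N})^{2^d}$, we obtain $|\sigma_{2N}-\sigma_N|\le C/N$. Each $\sigma_N$ is continuous in $V$ by dominated convergence.
\qed

For $V=\xi^2/2$, the field $\nabla\phi$ is centred Gaussian. Its covariance is the orthogonal projection $\Pi$ onto gradient fields, with symbol
\[
\hat\Pi_{ab}(k)=\frac{(e^{ik_a}-1)(e^{-ik_b}-1)}{\sum_c|e^{ik_c}-1|^2}\ ,\qquad\hat\Pi(0)=0\ ,\qquad k\in(-\pi,\pi]^d\ .
\]

Fix a smooth even $\chi:\R^d\to[0,1]$, equal to $1$ for $|k|\le1/2$ and to $0$ for $|k|\ge1$. For a power of two $2\le\ell\le N$, define $T_\ell$, from fields on $\La_{N/\ell}$ to fields on $\La_N$, by
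\[
\widehat{T_\ell\eta}(k)=\chi(\ell k)\hat\eta(\ell k)\ ,
\]
using unitary Fourier transforms. For a convolution operator $a$ on $\La_N$, let $\cD_\ell a$ be the one on $\La_{N/\ell}$ with symbol $\chi(k/2)\hat a(k/\ell)$. Then $\cD_\ell\cD_{\ell'}=\cD_{\ell\ell'}$, and $T_\ell a'T_\ell\tr$ has symbol $\chi(\ell k)^2\hat a'(\ell k)$. In particular
\begin{equation}\label{split}
\Pi=T_L(\cD_L\Pi)T_L\tr+\Gamma_L\ ,\qquad\hat\Gamma_L=(1-\chi(Lk)^2)\hat\Pi\ ,\qquad T_LT_L\tr+\Gamma_L\le1\ ,
\end{equation}
and $\Gamma_N=\Pi$. Poisson summation, applied for $\Gamma_L$ to each dyadic annulus of momenta, gives for every $n$
\begin{align}
|(T_\ell)_{xy}|&\le C_n\,\ell^{-d/2}\,|x/\ell-y|_+^{-n}\ ,\label{Tbound}\\
|\nabla^i\Gamma_L(x)|&\le C_n\,|x|_+^{-d-i}\,|x/L|_+^{-n}\ ,\qquad i=0,1\ .\label{Gbound}
\end{align}

\subsection{The forest formula and the Mayer expansion}

We use two standard tools, both recalled in \cite[\S\S2.4--2.5]{APS}.

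Let $S$ be a finite set. To each partition of $S$ associate the matrix with entry $1$ within blocks and $0$ elsewhere, and let $\mathcal K_S$ be the convex hull of these matrices. Entrywise multiplication by $\lambda\in\mathcal K_S$ preserves positive semidefiniteness. The Brydges--Kennedy--Abdesselam--Rivasseau formula \cite{BK,AR} states that for $f$ smooth on $\mathcal K_S$
\begin{equation}\label{bkar}
f(\mathbf1)=\sum_{\mathfrak F\text{ forest on }S}\int_{[0,1]^{\mathfrak F}}dt\ \Big(\prod_{l\in\mathfrak F}\frac\partial{\partial\lambda_l}\Big)f(\lambda(\mathfrak F,t))\ .
\end{equation}
Here $\lambda(\mathfrak F,t)\in\mathcal K_S$ has as its $ab$ entry the minimum of $t$ along the path from $a$ to $b$, and $0$ if there is no such path.

Next consider polymers $\gamma$ with nonempty supports $X_\gamma$, compatible when their supports are disjoint. Let $\phi^{\rm T}$ be the Ursell coefficients. If $\rho_\gamma\ge0$ and $\sup_x\sum_{X_\gamma\ni x}\rho_\gamma e^{|X_\gamma|}\le1$, then \cite{KP}
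\begin{equation}\label{kp}
\sum_{n\ge0}\frac1{n!}\sum_{\gamma_1,\ldots,\gamma_n}|\phi^{\rm T}(\gamma_0,\gamma_1,\ldots,\gamma_n)|\,\rho_{\gamma_1}\cdots\rho_{\gamma_n}\le e^{|X_{\gamma_0}|}\ .
\end{equation}
For activities in a commutative Banach algebra with norms at most $\rho_\gamma$, the Mayer series therefore converges absolutely. Its exponential is the partition function, since this is an identity of formal power series.

\subsection{Dipole chains}\label{chains}

We begin with the heuristics. A term $-z\cos(\omega\xi)$ in the potential describes dipoles of moment $\omega$, and an imaginary tilt acts on them as an electric field. One dipole has weight of order $ze^{-c\omega^2}$, which suggests that high frequencies are harmless. But $R$ dipoles placed head to tail leave only two charges, and have weight $(ze^{i\omega p_1}/2)^Re^{-O(\omega^2\log R)}$. The sum over $R$ diverges at distance $\omega^{-1}\log(2/z)$ from the real axis, which is where the potential itself becomes large.

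To make use of this we must exclude cancellations in the truncated correlation. For the Gaussian model on $\La_N$ put
\[
\mathfrak b_R=\sum_{x_2,\ldots,x_R}\langle e^{i\omega\nabla_1\phi(0)},e^{i\omega\nabla_1\phi(x_2)},\ldots,e^{i\omega\nabla_1\phi(x_R)}\rangle^{\rm T}\ .
\]

\begin{Lemma}\label{chain}
Fix $1<a<2$. If $\omega$ is large and $e^{\omega^3}\le N\le2e^{\omega^3}$, there is an integer $R$ with
\[
\frac{c\,\omega^a}{\log^2\omega}\le R\le\omega^a\qquad\text{and}\qquad\mathfrak b_R\ge e^{-C\omega^2\log\omega}\ .
\]
\end{Lemma}

\pf The moment of $n$ of these exponentials is $e^{-\omega^2\cE/2}$, with
\[
\cE(x_1,\ldots,x_n)=\sum_{i,j}\Pi_{11}(x_i-x_j)=(q,(-\Delta)^{-1}q)\ ,\qquad q=\sum_i(\delta_{x_i+e_1}-\delta_{x_i})\ .
\]
Let $\cE_n$ be the minimum over the positions. For $1\le n<N$ the charge $q$ is integer and nonzero, so $\cE_n\ge c_0=1/(4d)$. A straight chain gives
\[
\cE_n\le CN^{-d}\sum_{k\ne0}\min(n^2,|k|^{-2})\le C\log(1+n)\ .
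\]
This is the step that fails for $d=1$.

Let $R$ minimize $\cE_n/\sqrt n$ over $1\le n\le\omega^a$. The two bounds just proved give $R\ge c\omega^a/\log^2\omega$. We claim that
\begin{equation}\label{gap}
\cE_{n_1}+\cdots+\cE_{n_j}\ge\cE_R+c_0/4\qquad\text{if }n_1+\cdots+n_j=R,\ j\ge2\ .
\end{equation}
We have $\cE_{n_i}\ge\sqrt{n_i/R}\,\cE_R$. If all $n_i\le R/2$, the sum is at least $\sqrt2\,\cE_R$, which suffices. Otherwise, say, $n_1=(1-y)R$ with $y<1/2$. The sum $\Sigma$ of the other terms is at least $\max(c_0,\sqrt y\,\cE_R)$. The total is then at least $(1-y)\cE_R+\Sigma\ge\cE_R+(1-\sqrt y)\Sigma$, and (\ref{gap}) follows.

Call $(x_1,\ldots,x_R)$ good if its energy is at most $\cE_R+c_0/8$. Write the truncated correlation as a sum over partitions of products of moments. The moduli of the coefficients add up to at most $R^R$, and $R\log R=o(\omega^2)$. By (\ref{gap}), the truncated correlation of a good configuration is at least half its moment. So the good configurations contribute at least $\frac12e^{-\omega^2\cE_R/2}$.

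For the other configurations we use the tree formula that follows from (\ref{bkar}), see \cite[Lemma 4]{APS}. It expresses the truncated correlation as
\[
\sum_{\mathfrak F\text{ tree}}\ \prod_{\{i,j\}\in\mathfrak F}\big(-\omega^2\Pi_{11}(x_i-x_j)\big)\int dt\ \exp\Big(-\frac{\omega^2}2\sum_{i,j}\lambda_{ij}\Pi_{11}(x_i-x_j)\Big)\ .
\]
Since $\lambda$ is a convex combination of partition matrices, the last double sum is at least $\cE_R+c_0/8$. By (\ref{Gbound}), $\sum_x|\Pi_{11}(x)|\le C\log N\le C\omega^3$. These configurations therefore contribute at most
\[
R^R(C\omega^5)^Re^{-c_0\omega^2/16}e^{-\omega^2\cE_R/2}=o\big(e^{-\omega^2\cE_R/2}\big)
\]
in absolute value.
\qed

\subsection{Norms on polymer activities}

From here to the end of \S\ref{convex} we prove Theorem \ref{cluster}. We may increase $s$, so we take it to be an integer, and we set $M=2(d+1)s$. Fields $\eta$ take values in $\R^d$. For a smooth function $F$ of a field put
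\[
|F|_{\eta,h}=\sum_n\frac{h^{|n|}}{n!^s}|\partial^nF(\eta)|\ ,
\]
and let $|F|^\circ_{\eta,h}$ be the same sum without the term $n=0$.

\begin{Lemma}\label{norms}
\begin{itemize}
\item[(a)] $|FG|_{\eta,h}\le|F|_{\eta,h}|G|_{\eta,h}$ and $|e^F|_{\eta,h}\le\exp(\Re F(\eta)+|F|^\circ_{\eta,h})$.
\item[(b)] $|\partial^mF|_{\eta,2^{-s}h}\le m!^s(2^s/h)^{|m|}|F|_{\eta,h}$.
\item[(c)] If $T$ is a real matrix with $h'(\sum_j|T_{ij}|^{1/s})^s\le h$ for all $i$, then $|F\circ T|_{\eta,h'}\le|F|_{T\eta,h}$.
\end{itemize}
\end{Lemma}

\pf Parts (a) and (b) follow from Leibniz' rule and $n!\,m!\le(n+m)!\le2^{|n|+|m|}n!\,m!$. For (c), write
\[
\frac{\partial^n(F\circ T)}{n!}=\sum_k(\partial^mF)\circ T\ \prod_{i,j}\frac{T_{ij}^{k_{ij}}}{k_{ij}!}\ ,
\]
where $k$ runs over nonnegative integer matrices with column sums $n$, and $m$ denotes the row sums. Since $n!\ge\prod k_{ij}!$, the total coefficient of $|\partial^mF|$ in $|F\circ T|_{\eta,h'}$ is at most
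\[
\sum_k\prod_{i,j}\frac{(h'|T_{ij}|)^{k_{ij}}}{k_{ij}!^s}\le\Big(\sum_k\prod_{i,j}\frac{(h'|T_{ij}|)^{k_{ij}/s}}{k_{ij}!}\Big)^s\le\frac{h^{|m|}}{m!^s}\ .
\]
Here $k$ has row sums $m$, and the last step is the multinomial theorem.
\qed

A polymer is any nonempty set $X$ of sites. Put $w(X)=(1+{\rm diam}\,X)^M$. This weight is submultiplicative under connected unions. For a function $v\ge0$ on polymers and a convolution operator $a$, set
\[
\|v\|_A=\sup_x\sum_{X\ni x}A^{|X|}w(X)v(X)\ ,\qquad\|a\|_w=\sum_x|x|_+^M|a(x)|\ .
\]
The norm $\|\cdot\|_w$ is submultiplicative and dominates the operator norm. By Poisson summation, $\|\cD_\ell a\|_w\le C\|a\|_w$ uniformly in $\ell$.

A {\it gas} is a function
\[
G(\eta)=\sum_{\{X_i\}\text{ disjoint}}\prod_iF(X_i,\eta)\ ,
\]
where the activity $F(X,\cdot)$ depends only on the restriction $\eta_X$. We put
\[
\|F(X)\|_{h,\kappa}=\sup_\eta|F(X)|_{\eta,h}\,e^{-\frac\kappa2\|\eta_X\|^2}\ ,\qquad
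\|F\|_{h,\kappa,A}=\big\|\,\|F(\cdot)\|_{h,\kappa}\big\|_A\ .
\]
The gas is {\it reduced} if $F(X,\eta)=0$ whenever $\eta_x=0$ for some $x\in X$.

\subsection{A hypertree inequality}

A set function $G$ with $G(\emptyset)=1$ has a connected part $G^c$, defined by $G(S)=\sum_\pi\prod_{X\in\pi}G^c(X)$, the sum being over the partitions of $S$. Thus $G(S)$ is a gas on $S$ with activities $G^c(X)-\mathbf1\{|X|=1\}$. For a reduced gas, these are the original activities if we take $G(S)=G(\eta1_S)$.

For a set function $\cR$ with $\cR(\emptyset)=0$ and a family $\pi$ of disjoint sets, put
\[
\cR^\pi=\sum_{\pi'\subset\pi}(-1)^{|\pi\setminus\pi'|}\cR(\cup\pi')\ .
\]
A transversal of $\pi$ is a set made of one point from each member of $\pi$. A hypertree on $Y$ is a family of subsets with at least two points whose incidence graph with $Y$ is a tree. If $d_x$ is the number of members containing $x$, we set
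\[
\mathfrak T_v(Y)=\sum_{\mathcal T\text{ hypertree on }Y}\ \prod_{X\in\mathcal T}v(X)\prod_{x\in Y}d_x!\qquad(|Y|\ge2)\ .
\]
The next lemma is a variant of the differential equation method of \cite{BK}. We abbreviate $b(S)=\sum_{x\in S}b_x$.

\begin{Lemma}\label{hyper}
Let $G$ and $\cR$ be functions of $S\subset Y$ with values in a commutative Banach algebra. Suppose that for some numbers $b_x,b'_x$, $g_x\ge1$ and $v(X),v'(X)\ge0$,
\begin{gather*}
|e^{-t\cR(S)}|\le e^{tb(S)}\quad(0\le t\le1)\ ,\\
|\cR^\pi|\le\sum_{X\text{ transversal of }\pi}v(X)\prod_{x\in X}g_x\quad(|\pi|\ge2)\ ,\\
|G^c(\{x\})|\le e^{b'_x}\ ,\qquad|G^c(X)|\le v'(X)e^{b'(X)}\quad(|X|\ge2)\ .
\end{gather*}
Then $|(Ge^{-\cR})^c(Y)|\le e^{(b+b'+g)(Y)}\,\mathfrak T_{v+v'}(Y)$ for $|Y|\ge2$. Moreover, if $A\ge1$ and $\|v\|_{2A}\le1/2$, then $\|\mathfrak T_v\|_A\le\|v\|_{2A}$.
\end{Lemma}

\pf Let $G_t=Ge^{-t\cR}$. For a partition $\pi$ of $S$ we have $\cR(S)=\sum_{\emptyset\ne\pi'\subset\pi}\cR^{\pi'}$. Differentiating the definition of $G_t^c$ therefore gives, by induction on $|S|$,
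\[
\partial_tG^c_t(S)=-\cR(S)G^c_t(S)-\sum_{|\pi|\ge2}\cR^\pi\prod_{X\in\pi}G^c_t(X)\ .
\]
Let $\theta_t(S)$ be the sum over hypertrees on $S$ in which a member $X$ has weight $(v'(X)+tv(X))\prod_{x\in X}g_x$, with $\theta_t(\{x\})=1$. Removing a member $X$ splits a hypertree into pieces of which $X$ is a transversal. Hence
\[
\partial_t\theta_t(S)=\sum_{|\pi|\ge2}\Big(\sum_{X\text{ transversal of }\pi}v(X)\prod_{x\in X}g_x\Big)\prod_{X'\in\pi}\theta_t(X')\ .
\]
Duhamel's formula and induction on $|S|$ yield $|G_t^c(S)|\le e^{(tb+b')(S)}\theta_t(S)$. The first claim follows from $g^n\le n!\,e^g$.

For the second, root the hypertree at $x$, bound $w(Y)$ by $\prod_Xw(X)$, and sum from the leaves. We show by induction on the depth that a non-root site, together with all that hangs from it, contributes at most $2A$. Indeed each member hanging from that site then contributes at most $\epsilon=\|v\|_{2A}/(2A)\le1/4$. These members are unordered, so the site contributes at most
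\[
A\sum_{n\ge0}\frac{(n+1)!}{n!}\epsilon^n=\frac A{(1-\epsilon)^2}\le2A\ .
\]
The root contributes at most $A\sum_{n\ge1}\epsilon^n\le\|v\|_{2A}$.
\qed

\section{The near-Gaussian regime}\label{near}

Call a real symmetric convolution operator $B$ a {\it regular covariance with constant $b$} if it has two properties. First, $0\le B\le1$ and $\hat B(0)=0$. Second, its symbol at nonzero momenta is the restriction of a periodic function with $|\partial^n\hat B(k)|\le b|k|^{-|n|}$ for $|n|\le M+d+2$.

\begin{Proposition}\label{rg}
For all $\kappa_1\in(0,1)$ and $b$ there are $h_0,A,\epsilon_0>0$ with the following property. For every $N$, every regular covariance $B$ with constant $b$, and every gas on $\La_N$ with translation invariant activities satisfying $\|F\|_{h_0,\kappa_1,A}\le\epsilon_0$, one has $\int G\,d\mu_B\ne0$.
\end{Proposition}

In this section $C$ and $c$ depend only on $d,s,\kappa_1,b$.

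\subsection{Complex Gaussian measures}

Let $\kappa_*=(1+\kappa_1)/2$, and choose $\theta\in(0,1)$ so that
\[
K_0^{-2}:=(1+\theta^2)^{-1}-\kappa_*(1+\theta)>0\ .
\]
Put $A=2eK_0^d$ and $A'=100A$. Call a real matrix $T$ and a complex symmetric $n\times n$ matrix $\Gamma$ an {\it admissible pair} if
\[
\pm\Im\Gamma\le\theta\,\Re\Gamma\ ,\qquad
\begin{pmatrix}1-(1+\theta)^{-1}\Re\Gamma&T\\T\tr&1\end{pmatrix}\ge0\ .
\]
The second condition is equivalent to $TT\tr+(1+\theta)^{-1}\Re\Gamma\le1$. Admissibility is preserved by restriction to subsets of the indices. It is also preserved by entrywise multiplication with a positive semidefinite matrix that has unit diagonal.

Write $\Gamma=S(1+i\Theta)S\tr$ with $S$ real and $\Theta$ real diagonal, $\|\Theta\|\le\theta$. Let $\mu_\Gamma$ be the image under $S$ of the product of the one-dimensional Gaussian measures with variances $1+i\Theta_{jj}$. It is the complex measure with Fourier transform $e^{-(k,\Gamma k)/2}$.

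Each one-dimensional density has modulus at most $(2\pi)^{-1/2}e^{-x^2/(2+2\theta^2)}$. Also $\|T\eta+Sx\|^2\le\|\eta\|^2+(1+\theta)\|x\|^2$. Hence, for $0\le\kappa\le\kappa_*$,
\begin{equation}\label{regulator}
\int e^{\frac\kappa2\|T\eta+\zeta\|^2}|d\mu_\Gamma(\zeta)|\le K_0^n\,e^{\frac\kappa2\|\eta\|^2}\ .
\end{equation}
The same $\kappa$ appears on both sides, and this is what makes the iteration possible.

The usual rule $\partial_t\int F\,d\mu_{\Gamma_t}=\frac12\int(\partial,\dot\Gamma_t\partial)F\,d\mu_{\Gamma_t}$ holds for $F\in C_c^\infty$ by Fourier transformation. The identities derived from it extend to our activities by a cutoff, because (\ref{regulator}) holds, with another constant, for slightly larger $\kappa$.

\subsection{The integration of one scale}

\begin{Lemma}\label{step}
There is $c_1>0$ such that the following holds. Let $T=T_\ell$, and let $\Gamma$ be a convolution operator with $(T,\Gamma)$ admissible. Let $F$ be translation invariant, with
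\[
h\ge1\ ,\qquad0\le\kappa\le\kappa_*\ ,\qquad\|F\|_{h,\kappa,A}\le\epsilon\le c/(\ell^d+\|\Gamma\|_w)\ .
\]
Then $\int G(T\eta+\zeta)\,d\mu_\Gamma(\zeta)$ is a nonzero constant times a reduced, translation invariant gas $G'$ on $\La_{N/\ell}$. Its activities satisfy
\[
\|F'\|_{h',\kappa',A'}\le C\ell^d\epsilon\ ,\qquad h'=c_1\ell^{d/2}h\ ,\qquad\kappa'=\kappa+h'^{-2}\ .
\]
\end{Lemma}

\pf We call the sites $x\in\La_N$ fine and the sites $y\in\La_{N/\ell}$ coarse.

{\it The expansion.} Fix disjoint polymers $X_1,\ldots,X_n$, and apply (\ref{bkar}) on the set whose elements are these polymers and the coarse sites. We interpolate by replacing $\Gamma(x-x')$ with $\lambda_{xx'}\Gamma(x-x')$ and $T_{xy}$ with $\lambda_{xy}T_{xy}$, where a fine site stands for its polymer. The interpolated pair is admissible.

An edge between two polymers gives a sum of links $(\partial_x,\Gamma(x-x')\partial_{x'})$. An edge between a polymer and a coarse site gives a sum of links $T_{xy}(\eta_y,\partial_x)$. An edge between two coarse sites gives zero. The integral factorizes over the trees of the forest, and an isolated coarse site contributes $1$.

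For $\gamma=(X,Y)$ with $X\neq\emptyset$, let $\mathcal F(\gamma)$ be the sum over all linked trees whose polymers have union $X$ and whose coarse sites form $Y$. It depends only on $\eta_Y$, and it vanishes if $\eta_y=0$ for some $y\in Y$. We have obtained
\begin{equation}\label{double}
\int G(T\eta+\zeta)\,d\mu_\Gamma=\sum_{\{\gamma_i\}}\prod_i\mathcal F(\gamma_i)\ ,
\end{equation}
where the fine supports of the $\gamma_i$ are disjoint, and so are their coarse supports.

{\it The bound on one tree.} Let $d_x$ and $d_y$ count the links at a site. By (\ref{Tbound}), Lemma \ref{norms}(c) applies to the interpolated $T$ with radii $h'$ and $2^{-s}h$ if $c_1$ is small. A component of $\eta_y$ has seminorm at most $h'g_y$, where $g_y=1+|\eta_y|/h'$, and
\[
g_y^{d_y}\le d_y!\,e^{g_y}\le5\,d_y!\,e^{|\eta_y|^2/(2h'^2)}\ .
\]
By Lemma \ref{norms} and (\ref{regulator}), the $\|\cdot\|_{h',\kappa'}$ norm of a linked tree is at most
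\[
K_0^{d|X|}5^{|Y|}\prod_i\|F(X_i)\|_{h,\kappa}\prod_xd_x!^s\prod_yd_y!\prod_{\{x,x'\}}C|\Gamma(x-x')|\prod_{\{x,y\}}C\frac{h'}h|T_{xy}|\ .
\]

Give a link $l$ the length $|l|=|x-x'|$ or $|x/\ell-y|$, and let $w(\gamma)$ be the weight of the set $(X/\ell)\cup Y$. We claim that
\begin{equation}\label{volume}
w(\gamma)\prod_xd_x!^{s-1}\le\prod_iw(X_i)\prod_lC|l|_+^M\ .
\end{equation}
Choose a path in the tree between two points that realize the diameter. The polymers and links on this path pay for $w(\gamma)$. At a fine site $x$, let $d'_x\ge d_x-2$ be the number of links off the path. Their other endpoints are distinct, and $|l|_+^{-d-1}$ is summable over all possible endpoints. So
\[
d_x!\le4^{d_x}d'_x!\le C^{d_x}\prod|l|_+^{d+1}\ ,
\]
with the product over those $d'_x$ links. A link has at most two fine ends and $2(d+1)(s-1)\le M$, which proves (\ref{volume}). This is the usual volume effect of constructive field theory, as used in \cite{APS}.

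{\it The sum over trees.} Put $\rho_\gamma=A'^{|Y|}w(\gamma)\|\mathcal F(\gamma)\|_{h',\kappa'}$. We bound sums of $\rho_\gamma e^{|X|}$ by rooting the tree and summing from the leaves. After (\ref{volume}), a fine site carries the factor $eK_0^dd_x!$ and a coarse site the factor $5A'd_y!$. The weight of a $\Gamma$-link sums to at most $C\|\Gamma\|_w$. By (\ref{Tbound}), the weight of a $T$-link sums to at most $Cc_1$ over $y$, and to at most $Cc_1\ell^d$ over $x$.

We show by induction on the depth that a polymer entered at a given site, with all that hangs from it, contributes at most $\epsilon$, and that a coarse site contributes at most $10A'$. One branch at a fine site then contributes at most $C\|\Gamma\|_w\epsilon+10A'Cc_1$. One branch at a coarse site contributes at most $Cc_1\ell^d\epsilon$. Both are at most $1/4$ if $c_1$ and $c$ are small. As in Lemma \ref{hyper}, the sum over the branches at a site, with its factorial, is at most $2$. Since $2eK_0^d=A$, this closes the induction. A coarse root has at least one branch, so
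\begin{equation}\label{twosums}
\sum_{\gamma:\,X\ni x}\rho_\gamma e^{|X|}\le\epsilon\le1\ ,\qquad\sum_{\gamma:\,Y\ni y}\rho_\gamma e^{|X|}\le C\ell^d\epsilon\ .
\end{equation}

{\it Removal of the fine sites.} Introduce commuting variables $\varepsilon_y$ with $\varepsilon_y^2=0$. Then (\ref{double}) is the sum of the coefficients of the partition function of polymers with supports $X$ and activities $\mathcal F(\gamma)\prod_{y\in Y}\varepsilon_y$. For fixed $\eta$, give $\varepsilon_y$ the norm $e^{-\kappa'|\eta_y|^2/2}$. The Mayer series converges by (\ref{twosums}). It equals $\sum_YF'(Y)\prod_{y\in Y}\varepsilon_y$, where
\[
F'(Y)=\sum_{n\ge1}\frac1{n!}\sum_{\substack{\gamma_1,\ldots,\gamma_n\\Y_1\sqcup\cdots\sqcup Y_n=Y}}\phi^{\rm T}(\gamma_1,\ldots,\gamma_n)\prod_i\mathcal F(\gamma_i)\ .
\]
Thus (\ref{double}) equals $e^{F'(\emptyset)}G'$. The $Y_i$ are disjoint, so the regulators multiply, and $w(Y)\le\prod_iw(\gamma_i)$ on clusters. Single out the $\gamma_i$ that contains $y$, and apply (\ref{kp}) and the second bound in (\ref{twosums}).
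\qed

\subsection{The extraction of the quadratic part}

\begin{Lemma}\label{extract}
Let $G'$ be a reduced, translation invariant gas with $\|F'\|_{h',\kappa',A'}\le\epsilon'\le c$, and let $h''\le2^{-s}h'$. Then
\[
G'(\eta)=\exp\Big(\big(u,\textstyle\sum_y\eta_y\big)-\frac12(\eta,a\eta)\Big)\,G''(\eta)\ ,
\]
where $u\in\mathbb C^d$, $a$ is a symmetric convolution operator, and $G''$ is a translation invariant gas. Moreover
\[
\|a\|_w\le C\epsilon'/h'^2\ ,\qquad\|F''\|_{h'',\kappa'+4h''^{-2},A}\le C(h''/h')^3\epsilon'\ .
\]
\end{Lemma}

\pf Take for the exponent the second order Taylor polynomial $P$ of $\log G'$ at $0$. Because the gas is reduced, only polymers with one or two sites contribute to $P$. The coefficient joining $x\ne y$ is $\partial_x\partial_yF'(\{x,y\},0)$. This gives $|u|\le C\epsilon'/h'$ and the bound on $a$.

Apply Lemma \ref{hyper} in the algebra of Taylor series at $\eta$, with norm $|\cdot|_{\eta,h'}$, to $G(S)=G'(\eta1_S)$ and $\cR(S)=P(\eta1_S)$. We take
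\[
g_y=1+\frac{|\eta_y|}{h'}\ ,\qquad b_y=1+\frac{|\eta_y|^2}{h'^2}\ ,\qquad b'_y=\log2+\frac{\kappa'}2|\eta_y|^2\ .
\]
We also take $v'=\|F'(\cdot)\|_{h',\kappa'}$ and $v(\{x,y\})=h'^2|a(x-y)|$, with $v=0$ on larger sets. The hypotheses hold because $|\cR(S)|\le C\epsilon'b(S)$. Furthermore
\[
e^{b_y+b'_y+g_y}\le25\,e^{\frac12(\kappa'+3h'^{-2})|\eta_y|^2}\ .
\]
On singletons, $F''=F'e^{-\cR}+(e^{-\cR}-1)$ is bounded directly. Since $A'=100A$, we get
\[
\|F''\|_{h',\kappa'+3h'^{-2},2A}\le C\epsilon'\ .
\]

Each $F''(X)$ is a polynomial without constant term in the functions $G''(\eta1_S)-1$. It therefore vanishes to third order at $0$, and
\[
F''(X,\eta)=\frac12\int_0^1(1-t)^2\sum_{i,j,k}\eta_i\eta_j\eta_k\,\partial_i\partial_j\partial_kF''(X,t\eta)\,dt\ ,
\]
where $i,j,k$ run over the components of $\eta_X$. Lemma \ref{norms} gives
\[
|F''(X)|_{\eta,h''}\le C|X|^3\Big(\frac{h''+\|\eta_X\|}{h'}\Big)^3\sup_{0\le t\le1}|F''(X)|_{t\eta,h'}\ .
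\]
We conclude with $|X|^3\le C2^{|X|}$ and $(1+y)^3\le6e^{y^2/2}$, applied to $y=\|\eta_X\|/h''$.
\qed

\subsection{The iteration}

We now prove Proposition \ref{rg}. For a symmetric $a$ with $\|a\|_w\le\theta/4$, put $\mathsf C[B,a]=B(1+aB)^{-1}$. It has the form $B^{1/2}(1+E)B^{1/2}$ with $\|E\|\le\theta/2$. Hence
\[
\pm\Im\mathsf C\le\theta\,\Re\mathsf C\ ,\qquad\Re\mathsf C\le1+\theta\ .
\]
The measure $\mu_{\mathsf C[B,a]}$ is a nonzero multiple of $e^{-(\eta,a\eta)/2}d\mu_B$.

Let $B_0=B$ and $B_j=\cD_{\ell^j}B$. These covariances are regular with a common constant. Put
\[
h_j=2^jh_0\ ,\qquad\kappa^{(j)}=\kappa_1+5\sum_{i=1}^jh_i^{-2}\ ,
\]
and take $h_0\ge1$ so large that $\kappa^{(j)}\le\kappa_*$ for all $j$. Starting from $G_0=G$ and $a_0=0$, we construct gases $G_j$ and operators $a_j$ on $\La_{N/\ell^j}$ such that
\[
\|F_j\|_{h_j,\kappa^{(j)},A}\le2^{-j}\epsilon_0\ ,\qquad\|a_j\|_w\le C\ell^d\epsilon_0\ ,
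\]
and such that $I_j=\int G_j\,d\mu_{\mathsf C[B_j,a_j]}$ is a nonzero multiple of $I_0$.

Suppose this has been done at step $j$, and that $N/\ell^j\ge\ell$. Comparing symbols,
\[
\mathsf C[B_j,a_j]=T_\ell\,\mathsf C[B_{j+1},\cD_\ell a_j]\,T_\ell\tr+\Gamma\ ,\qquad\hat\Gamma=(1-\chi(\ell k)^2)\,\hat{\mathsf C}[B_j,a_j]\ .
\]
The pair $(T_\ell,\Gamma)$ is admissible. In the formula for $\Gamma$ we may replace $\hat B_j$ by $(1-\chi(2\ell k))\hat B_j$. The derivatives of this symbol, up to order $M+d+2$, are bounded in terms of $\ell$. For $\epsilon_0$ small, the Neumann series then gives $\|\Gamma\|_w\le C(\ell)$.

Apply Lemma \ref{step}, and then Lemma \ref{extract} with $h''=h_{j+1}$. Fubini's theorem is justified by (\ref{regulator}). The linear term drops out, since $\hat B_{j+1}(0)=0$ forces $\sum_y\eta_y=0$. The quadratic term is absorbed by setting $a_{j+1}=\cD_\ell a_j+a$, and we let $G_{j+1}=G''$.

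The new activities have norm at most $C\ell^{-3d/2}\ell^d\,2^{-j}\epsilon_0$. We fix $\ell$ so large that this is at most $2^{-j-1}\epsilon_0$ and that $h''\le2^{-s}h'$. The operator $a_{j+1}$ is a sum of terms $\cD_{\ell^i}a$, one from each step so far, and their norms decrease geometrically. This gives the bound on $a_{j+1}$. All smallness conditions hold once $\epsilon_0$ is small in terms of $\ell$.

When the torus has side less than $\ell$, we have $|G_j-1|\le(e^{\ell^d\epsilon_0}-1)e^{\kappa_*\|\eta\|^2/2}$. By (\ref{regulator}) with $T=0$,
\[
|I_j-1|\le K_0^{d\ell^d}(e^{\ell^d\epsilon_0}-1)<1
\]
for $\epsilon_0$ small.
\qed

\section{The uniformly convex regime}\label{convex}

After rescaling $\phi$ we may assume $c_+=1$. Put $U=\sV-\frac12|\xi|^2$, $\kappa_0=1-c_-$ and $\kappa_1=(1+\kappa_0)/2$. Then $-\kappa_0\le D^2U\le0$, and $\cZ_N(\sV+f)$ is a positive multiple of
\[
\int e^{-\sum_u(U+f)(\xi_u)}\,d\mu_\Pi(\xi)\ .
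\]
We shall integrate out $\Gamma_L$ in (\ref{split}) for a large $L\le N$. A site $y\in\La_{N/L}$ labels the block $\square_y=Ly+[0,L)^d$. In this section, constants do not depend on $L$.

\subsection{A linear estimate}

\begin{Lemma}\label{meyers}
There is $\alpha>2$ with the following property. Write $[v]_x=\sup_t\|v(t)\|_{\ell^\alpha(\square_x)}$, the supremum being over a bounded time interval. Suppose that
\[
v(t)=v^0(t)-\int_0^te^{-(t-t')}\Gamma_L\big(a(t')v(t')+v^1(t')\big)dt'\ ,
\]
where $a(t)$ acts at each site by a matrix of operator norm at most $\kappa_1$. Then for every $n$
\[
[v]_x\le C_n\sum_y|x-y|_+^{-n}\big([v^0]_y+[v^1]_y\big)\ .
\]
\end{Lemma}

\pf The operator $\Gamma_L$ has norm at most $1$ on $\ell^2$. By (\ref{Gbound}) and the Calder\'on--Zygmund theorem on doubling spaces \cite{CW}, it is bounded on $\ell^4$ uniformly in $L$ and $N$. By Riesz--Thorin interpolation, its norm on $\ell^\alpha$ is at most $\kappa_1^{-1/3}$ for some $\alpha>2$.

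Let $\varpi(u)=(1+\mu|u/L-x|)^{-n}$ with $\mu\le1$. For $y=|u-u'|/L$ we have
\[
|\varpi(u)/\varpi(u')-1|\le n\mu y(1+y)^{n-1}\ .
\]
By (\ref{Gbound}), $\varpi\Gamma_L\varpi^{-1}-\Gamma_L$ has norm at most $C_n\mu$ on $\ell^\alpha$. So for $\mu$ small, $\varpi\Gamma_L\varpi^{-1}$ has norm at most $\kappa_1^{-2/3}$, and the equation is a contraction for the norm $\sup_t\|\varpi v(t)\|_{\ell^\alpha}$. The estimate follows.
\qed

\subsection{The effective potential and its derivatives}

With a small constant $c_2$ fixed below, set
\[
H=c_2L^{d/2-d/\alpha}\ ,\qquad\delta=L^{-d}/H\ ,\qquad z=L^{-d}/8\ ,\qquad\rho=z\delta/2\ .
\]
The gain $H\to\infty$ comes from $\alpha>2$.

We first replace the complex perturbation by a complex mixture of real ones. If $\|f\|_{s,r}\le\rho$, then $e^{-f}-1=z(f_1+if_2)$ with $f_1,f_2$ real and of norm at most $\delta$. Put $W_0=0$ and $W_j=-\log(1+f_j)$. Then $\|W_j\|_{s,r}\le2\delta$ and
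\[
e^{-f}=(1-z-iz)e^{-W_0}+ze^{-W_1}+iz\,e^{-W_2}\ .
\]
We regard the coefficients as the complex law of independent labels $\iota(u)\in\{0,1,2\}$, one at each site, with average $\mathbb E_\iota$. This law has total mass $1$. Its total variation on one block is at most $(1+4z)^{L^d}\le2$.

Fix the labels. For $\bar\xi=(\xi,\xi')\in\R^d\times[0,\delta]$ put
\[
\bar U_u(\bar\xi)=U(\xi)+\xi'\delta^{-1}W_{\iota(u)}(\xi)\ .
\]
The derivatives of $\bar U_u$ of order $j\ge2$ are bounded by $C^jj!^s$. For $L$ large, its Hessian in $\xi$ has norm at most $\kappa_1$.

Give each block the variable $\bar\eta_y=(\eta_y,\tau_y)$, where $\tau_y\in[0,\tau_0]$ and $\tau_0=\delta L^{d/2}\le1/H$. Let $\tilde T$ be any real matrix obeying the bounds (\ref{Tbound}) with $\ell=L$. Put $(\bar T\bar\eta)_u=((\tilde T\eta)_u,L^{-d/2}\tau_y)$ for $u\in\square_y$, and define
\[
\cU(\bar\eta)=-\log\int\exp\Big(-\sum_u\bar U_u\big((\bar T\bar\eta)_u+(\zeta_u,0)\big)\Big)d\mu_{\Gamma_L}(\zeta)\ .
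\]
Thus $\tau_y$ switches on the perturbation in the block $\square_y$. Indices $i,j,k$ will denote scalar components of $\bar\eta$, and $y_i$ is the block of $i$. Suprema are taken over $\bar\eta$ and $\iota$.

\begin{Lemma}\label{derivs}
For every $n$,
\begin{equation}\label{hess}
\sup|\partial_i\partial_j\cU|\le C_n|y_i-y_j|_+^{-n}\ .
\end{equation}
If $c_2$ is small enough, then also
\begin{equation}\label{high}
\sum_{m\ne0}\frac{H^{|m|}}{m!^s}\,w(\{y_i\}\cup{\rm supp}\,m)\,\sup|\partial^m\partial_i\cU|\le CH\ ,
\end{equation}
where ${\rm supp}\,m$ is the set of blocks on which the multi-index $m$ is nonzero.
\end{Lemma}

\pf Write $\zeta=\Gamma_L^{1/2}X$ with $X$ standard Gaussian. The interacting law of $X$ is uniformly log-concave, so its Langevin dynamics, started at $0$, converges in Wasserstein distance. In terms of $\xi=\tilde T\eta+\zeta$, this dynamics reads
\[
\xi(t)=\tilde T\eta+\zeta^0(t)-\int_0^te^{-(t-t')}\Gamma_L\,D_\xi\bar U(\bar\xi(t'))\,dt'\ .
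\]
Here $\zeta^0$ is an Ornstein--Uhlenbeck process independent of $\bar\eta$, and the last component of $\bar\xi$ is that of $\bar T\bar\eta$. If $\bar T_i$ denotes column $i$ of $\bar T$, then
\begin{equation}\label{force}
\partial_i\cU=\lim_{t\to\infty}\mathbb E\,\big(\bar T_i,D\bar U(\bar\xi(t))\big)\ .
\end{equation}
We bound all derivatives of the right-hand side uniformly in the time and the noise. The bounds pass to the limit by the Arzel\`a--Ascoli theorem.

With $\alpha'$ the conjugate exponent, (\ref{Tbound}) gives
\begin{equation}\label{columns}
\|\bar T_i\|_{\ell^\alpha(\square_x)}\le C_n\frac{c_2}H|x-y_i|_+^{-n}\ ,\qquad
\|\bar T_i\|_{\ell^{\alpha'}(\square_x)}\le C_n\frac H{c_2}|x-y_i|_+^{-n}\ .
\end{equation}
For a list $I$ of indices, the chain rule gives $\partial_ID\bar U(\bar\xi)=D^2\bar U\,\partial_I\bar\xi+\mathcal N_I$. Since the $\ell^\alpha$ norm dominates the supremum norm,
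\[
[\mathcal N_I]_x\le\sum_{|\pi|\ge2}C^{|\pi|}|\pi|!^s\prod_{I'\in\pi}[\partial_{I'}\bar\xi]_x\ ,
\]
where $\pi$ runs over the partitions of $I$. Lemma \ref{meyers} applies to $v=\partial_I\xi$ with $a=D_\xi^2\bar U$. The source terms are controlled by $\bar T_i$ when $I=(i)$, and by $\mathcal N_I$ otherwise. For $I=(j)$, H\"older's inequality and (\ref{columns}) now give (\ref{hess}).

For (\ref{high}), let $q=1/s$ and
\[
\mathfrak m_J=\sup_x\sum_{n=1}^J\frac1{n!}\sum_{I=(i_1,\ldots,i_n)}\Big(H^nw(\{x,y_{i_1},\ldots,y_{i_n}\})\sup[\partial_I\bar\xi]_x\Big)^q\ .
\]
The inner supremum now also covers the noise and the time interval. The function $y\mapsto y^q$ is subadditive, and it turns $|\pi|!^s$ into $|\pi|!$. This factorial is cancelled because the blocks of $\pi$ are unordered. Hence the same sum, formed with $\mathcal N_I$ in place of $\partial_I\bar\xi$, is at most $\sum_{l\ge2}(C\mathfrak m_{J-1})^l$.

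Moving the root from $y$ to $x$ costs a factor $|x-y|_+^M$ in $w$. So Lemma \ref{meyers}, with $(n-M)q>d$, gives
\[
\mathfrak m_J\le Cc_2^q+\sum_{l\ge2}(C\mathfrak m_{J-1})^l\ ,\qquad\mathfrak m_0=0\ .
\]
For $c_2$ small, induction yields $\mathfrak m_J\le2Cc_2^q$. A bound of the same order holds for $D\bar U(\bar\xi)$. By (\ref{force}) and (\ref{columns}),
\[
\sum_{m\neq0}\frac1{m!}\Big(H^{|m|}w(\{y_i\}\cup{\rm supp}\,m)\sup|\partial^m\partial_i\cU|\Big)^q\le CH^q\ .
\]
Now use $\sum_ma_m\le(\sum_ma_m^q)^s$ for nonnegative $a_m$.
\qed

\subsection{The change of reference measure}

Let $\cU^0(\eta)$ be the effective potential for $\tilde T=T_L$ and $\tau=0$. We have
\[
-\kappa_0\le D^2\cU^0\le0\ .
\]
The upper bound holds because $U$ is concave. For the lower bound, (\ref{split}) shows that
\[
\frac{\kappa_0}2\|\eta\|^2+\frac12\|X\|^2+\sum_uU\big((T_L\eta+\Gamma_L^{1/2}X)_u\big)
\]
is jointly convex in $(\eta,X)$, and Pr\'ekopa's theorem applies. Put
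\[
Q=D^2\cU^0(0)\ ,\qquad J=(1+Q)^{-1/2}\ ,\qquad B=J^{-1}(\cD_L\Pi)(1+Q\cD_L\Pi)^{-1}J^{-1}\ .
\]
Since $0\le\cD_L\Pi\le1$, we have $0\le B\le1$. Also $\hat B(0)=0$.

By (\ref{hess}), which does not involve $c_2$, the kernel of $Q$ decays faster than any power. So $\hat Q$ extends to a trigonometric polynomial with uniformly bounded derivatives and with norm at most $\kappa_0+CL/N$. If $N/L$ exceeds a constant, this norm is at most $\kappa_1$. The binomial and Neumann series then show that $J$ has a rapidly decaying kernel and that $B$ is regular with a constant $b$ independent of $L$ and $N$. If $N/L$ is bounded there are boundedly many momenta, and the same conclusions are immediate.

From now on we take $\tilde T=T_LJ$, which obeys (\ref{Tbound}), and we fix $c_2$ accordingly. Let $\cR(\bar\eta)$ be $\cU(\bar\eta)$ minus the second order Taylor polynomial of $\eta\mapsto\cU(\eta,0)=\cU^0(J\eta)$ at $0$. Because $Q\le0$,
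\[
D_\eta^2\cR(\eta,0)\ge-J(\kappa_0+Q)J\ge-\kappa_0\ .
\]
Moreover, turning $\tau_y$ on changes $\cU$ by at most $2\delta L^d=2/H$. Hence
\begin{equation}\label{stable}
\cR(\eta1_S,\tau_01_S)\ge-\frac{\kappa_0}2\|\eta_S\|^2-\frac2H|S|\ .
\end{equation}

Now use (\ref{split}), absorb the quadratic Taylor term into the Gaussian measure, and change variables by $J$. The linear term vanishes by translation invariance and $\hat B(0)=0$. We find that $\cZ_N(\sV+f)$ is a positive multiple of
\begin{equation}\label{entry}
\int G\,d\mu_B\ ,\qquad G(\eta)=\mathbb E_\iota\,e^{-\cR(\eta,\tau_0)}\ .
\end{equation}

\subsection{The bound on the polymer activities}

Let $h=h_0$, $A$ and $\epsilon_0$ be given by Proposition \ref{rg} for our $\kappa_1$ and $b$. Constants may now depend on them. Put $\bar\eta_y=(\eta_y,\tau_0)$ and $\cR(S)=\cR(\bar\eta1_S)$. This depends only on the fields and labels in the blocks of $S$. So the function $G$ in (\ref{entry}) is a gas, with the translation invariant activities
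\[
F(Y)=\mathbb E_\iota\,(e^{-\cR})^c(Y)-\mathbf1\{|Y|=1\}\ .
\]

\begin{Lemma}\label{small}
For $L$ large, $\|F\|_{h,\kappa_1,A}\le CH^{-1/2}$.
\end{Lemma}

\pf The average over $\iota$ costs a factor $2^{|Y|}$, so it suffices to prove bounds that are uniform in $\iota$. Fix $Y$ and $\eta_Y$. We apply Lemma \ref{hyper} with $G\equiv1$ and the norm $|\cdot|_{\eta,h}$.

{\it Stability.} The first $\eta$-derivatives of $\cR$ vanish at $\bar\eta=0$. So (\ref{hess}) and (\ref{high}) give $|\cR(S)|^\circ_{\eta,h}\le C\sum_{x\in S}(1+|\eta_x|)$. By (\ref{stable}) and Lemma \ref{norms}(a), we may take
\[
b_x=\frac{\kappa_0}2|\eta_x|^2+C(1+|\eta_x|)\ .
\]

{\it Links.} For $t\in[0,1]^\pi$, let $t\bar\eta$ be the field $\bar\eta$ multiplied by $t_S$ on each $S\in\pi$, and zero elsewhere. Then
\[
\cR^\pi=\int_{[0,1]^\pi}dt\sum_{X\text{ transversal}}\ \sum_{(i_x)_{x\in X}}\ \prod_{x\in X}\bar\eta_{i_x}\ \Big(\prod_{x\in X}\partial_{i_x}\cR\Big)(t\bar\eta)\ ,
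\]
where $i_x$ runs over the components at $x$. Each factor $\bar\eta_{i_x}$ has seminorm at most $C(1+|\eta_x|)$. The seminorm of the last factor is a sum over further derivatives $\partial^m$.

Consider first the terms of total order $|X|+|m|\ge3$. Bound them by suprema, and call the result $v_0(X)$, with the constant $C^{|X|}$ included. To estimate $\|v_0\|_{A_1}$ for a constant $A_1$, write the total derivative as $\partial^n\partial_{i_x}$, where $x$ is the pinned site and $|n|\ge2$. A given $n$ arises in at most $2^{|n|}$ ways, and $n!\le2^{|n|}m!$. So (\ref{high}) gives, for $H$ large,
\[
\|v_0\|_{A_1}\le\big(C(A_1)/H\big)^2\,CH\le C'(A_1)/H\ .
\]

There remain the terms $\partial_i\partial_j\cR(t\bar\eta)$ with $X=\{x,y\}$. If $i$ or $j$ is a $\tau$-variable, the term comes with a factor $\tau_0\le1/H$, and (\ref{hess}) suffices. Otherwise it vanishes at $\bar\eta=0$. By (\ref{high}), third derivatives satisfy $\sup|\partial_i\partial_j\partial_k\cU|\le CH^{-1}|y_i-y_k|_+^{-M}$. The term is therefore at most
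\[
CH^{-1}\min(\gamma_x,\gamma_y)\ ,\qquad\gamma_x=1+\sum_{x'\in Y}|x-x'|_+^{-M}|\eta_{x'}|\ .
\]
Taking the geometric mean with (\ref{hess}), it is at most $CH^{-1/2}|x-y|_+^{-M-d-1}(\gamma_x\gamma_y)^{1/4}$.

Since $\gamma_x\ge1+|\eta_x|$, the hypothesis on $\cR^\pi$ holds with $g_x=\gamma_x^{5/4}$ and a function $v$, independent of $Y$ and $\eta$, such that $\|v\|_{A_1}\le C(A_1)H^{-1/2}$ for $H$ large. By Young's convolution inequality, $g(Y)\le C\sum_{x\in Y}(1+|\eta_x|^{5/4})$. As $\kappa_1>\kappa_0$, it follows that
\[
e^{(b+g)(Y)}\le C^{|Y|}e^{\frac{\kappa_1}2\|\eta_Y\|^2}\ .
\]
Lemma \ref{hyper} now gives the required bound for the polymers with $|Y|\ge2$.

{\it Single sites.} At $\eta=0$, the function $\cR(\{x\})$ is at most $2/H$ in modulus, and its first two derivatives are $O(\tau_0)$. With (\ref{high}), Taylor's formula gives $|\cR(\{x\})|_{\eta,h}\le CH^{-1}(1+|\eta_x|)^3$. Finally use $e^{-\cR}-1=-\int_0^1\cR e^{-t\cR}dt$ and the stability bound.
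\qed

\subsection{The clustering estimate}

We can now prove Theorem \ref{cluster}. Fix $L$ so large that $CH^{-1/2}\le\epsilon_0$; this fixes $\rho$. For $N\ge L$, (\ref{entry}), Lemma \ref{small} and Proposition \ref{rg} show that $\cZ_N(\sV+f)\ne0$. For $N<L$ the same is clear, since $|e^{-\sum_xf}-1|\le e^{\rho L^d}-1<1$.

The function
\[
\mathcal P(f)=N^{-d}\log\frac{\cZ_N(\sV+f)}{\cZ_N(\sV)}
\]
is therefore holomorphic on the ball of radius $\rho$. It satisfies $\mathcal P(0)=0$ and $\Re\mathcal P\le\rho$. The Borel--Carath\'eodory inequality on complex lines gives (\ref{logbound}).

The left-hand side of (\ref{cumbound}) equals $|\partial_{z_1}\cdots\partial_{z_n}\mathcal P(\sum_iz_if_i)|$ at $z=0$. Cauchy's estimate on the circles $|z_i|=\rho/(2n\|f_i\|_{s,r})$, together with $n^n\le e^nn!$, gives (\ref{cumbound}).
\qed

\section{The loss of analyticity in the tilt}\label{loss}

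\subsection{Propagation of the Gaussian lower bound}

Let $I=\{p+ue_1:|u|\le2\epsilon\}$ be a segment of tilts, with $\epsilon>0$. Denote by $\mathcal B(I,K,\nu)$ the set of smooth functions on $I$ that satisfy (\ref{gevrey}). By the Arzel\`a--Ascoli theorem it is closed under pointwise limits.

\begin{Proposition}\label{key}
Let $s>1$ and $1<\nu<(3-1/s)/2$. Let $\omega$ range over an unbounded set of positive numbers, and let $W_\omega$ be real trigonometric polynomials with a common period. Assume that
\begin{itemize}
\item $\sup_\omega\|W_\omega\|_{s,r}<\infty$ for some $r>0$, and $\inf_{\omega,\xi}W_\omega''(\xi)>-1$;
\item the term of highest frequency in $W_\omega$ is $-e^{-\omega^{1/s}}\cos(\omega\xi)$.
\end{itemize}
Fix $I$, $K$ and a compact set $E\subset[0,1]$ of positive Lebesgue measure. Then for every large $\omega$ there is $t\in E$ such that $\sigma(\xi^2/2+tW_\omega,\cdot)$ is at uniform distance greater than $e^{-\omega^3}$ from $\mathcal B(I,K,\nu)$ on $I$.
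\end{Proposition}

\pf Suppose this fails for arbitrarily large $\omega$. Constants in this proof do not depend on $\omega$. Take $N$ and $R$ as in Lemma \ref{chain}, with $a=2-1/s$, and put $k=\omega R\le\omega^3$. Define
\[
\Phi(t,u)=\sigma_N(\xi^2/2+tW_\omega,p+ue_1)-\sigma_N(\xi^2/2,p+ue_1)\ .
\]
Apply Theorem \ref{cluster} around each $t\in[0,1]$, with $r$ reduced as in Lemma \ref{norms}(b). It shows that $\Phi$ extends holomorphically in $t$ to a convex complex neighbourhood $\Omega$ of $[0,1]$, with $|\Phi|\le C$. Neither $\Omega$ nor $C$ depends on $\omega$ or on $u\in\R$.

Since $\nu>1$, there is a function $\psi$ of integral $1$, supported in $[-\epsilon,\epsilon]$, with $|\psi^{(n)}|\le C^{n+1}n!^\nu$. Put
\[
\Psi(t,u)=\int\Phi(t,u+v)\,\psi(v)\,e^{-ikv}\,dv\ .
\]
Let $t\in E$. By our assumption and Lemma \ref{limit}, $\Phi(t,\cdot)$ is within $Ce^{-\omega^3}$ of a function in $\mathcal B(I,C,\nu)$. Integrating by parts about $ck^{1/\nu}$ times, we obtain
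\begin{equation}\label{tiny}
|\Psi(t,u)|\le Ce^{-ck^{1/\nu}}\qquad(|u|\le\epsilon)\ .
\end{equation}

The set $E$ has positive length, hence positive harmonic measure in $\Omega\setminus E$. The two constants theorem \cite[\S4.3]{Ra} says that a holomorphic function bounded by $1$ on $\Omega$ and by $\varepsilon$ on $E$ is bounded by $\varepsilon^c$ on a given compact subset of $\Omega$. So (\ref{tiny}) holds, with a smaller $c$, for all $t$ in a fixed complex disc around $0$. By Cauchy's estimate, the coefficient $\Psi_R(u)$ of $t^R$ in $\Psi$ satisfies
\begin{equation}\label{coef}
|\Psi_R(u)|\le C^R\quad(u\in\R)\ ,\qquad|\Psi_R(u)|\le C^Re^{-ck^{1/\nu}}\quad(|u|\le\epsilon)\ .
\end{equation}

On the other hand, the coefficient of $t^R$ in $\Phi$ is $\pm(R!N^d)^{-1}$ times the $R$-th Gaussian cumulant of
\[
\sum_{x,i}W_\omega\big(p_i+u\delta_{i1}+\nabla_i\phi(x)\big)\ .
\]
It is a trigonometric polynomial in $u$ with highest frequency $k$. This frequency arises only by choosing $i=1$ and the frequency $+\omega$ in each of the $R$ arguments. Since $\int\psi=1$, the polynomial $\Psi_R$ has the same leading coefficient. By Lemma \ref{chain} and $R\omega^{1/s}\le\omega^2$, its modulus is
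\[
\Big(\frac{e^{-\omega^{1/s}}}2\Big)^R\frac{\mathfrak b_R}{R!}\ge e^{-C\omega^2\log\omega}\ .
\]

By Jensen's formula, the logarithm of the modulus of the leading coefficient of a trigonometric polynomial is at most the mean of the logarithm of its modulus over a period. The period is fixed, so (\ref{coef}) gives
\[
-C\omega^2\log\omega\le CR-ck^{1/\nu}\ .
\]
But $R\le\omega^2$, $k\ge c\,\omega^{3-1/s}/\log^2\omega$ and $(3-1/s)/\nu>2$. This is a contradiction for large $\omega$.
\qed

\subsection{Generic potentials}

We prove Theorem \ref{generic}. After rescaling $\phi$ and $p$ we may assume $c_-+c_+=2$.

The potentials $\xi^2/2+W$, with $W$ an even trigonometric polynomial and $\sup|W''|<c_+-1$, are dense in $\mathcal V^j$. To see this, start from $W=V-\xi^2/2$. Cut off $W''$ outside a large interval. Further out, add wide symmetric bumps to $W''$, respecting the bound $|W''|\le c_+-1$, so that $W$ becomes constant near infinity. Then periodize, take a Fej\'er mean, and multiply by a number slightly less than $1$.

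Take $I$ with rational $p$ and $\epsilon$, an integer $K$, and a rational $\nu\in(1,3/2)$. By Lemma \ref{limit}, the set
\[
\mathcal A=\{V\in\mathcal V^j:\ \sigma(V,\cdot)|_I\in\mathcal B(I,K,\nu)\}
\]
is closed. Suppose it has an interior point, which we may take of the form $\xi^2/2+W$ just described.

Choose $s$ with $\nu<(3-1/s)/2$, and $r$ with $sr^{1/s}\le1$. Let $\omega$ run over the large multiples of the fundamental frequency of $W$, and put
\[
W_\omega=W-e^{-\omega^{1/s}}\cos(\omega\xi)\ .
\]
Since $\|\cos(\omega\,\cdot)\|_{s,r}\le\exp(s(r\omega)^{1/s})$, the hypotheses of Proposition \ref{key} hold. Also $W_\omega\to W$ uniformly with all derivatives. So there is an interval $E=[1-\epsilon',1]$ such that $\xi^2/2+tW_\omega\in\mathcal A$ for all $t\in E$ and all large $\omega$. This contradicts Proposition \ref{key}.

Each of the countably many sets $\mathcal A$ is thus closed and nowhere dense. A potential satisfying (\ref{gevrey}) on an open set, with $\nu<3/2$, belongs to one of them. Baire's theorem completes the proof.
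\qed

\subsection{The explicit family}

We prove Theorem \ref{explicit}. Write $V_t=\xi^2/2+tW$. Then $|W''|\le\sum_j\omega_j^2e^{-\sqrt{\omega_j}}<1/100$. Since $\|\cos(\omega\,\cdot)\|_{2,1/16}\le e^{\sqrt\omega/2}$, the function $W$ and all its derivatives belong to $\cG_{2,1/16}$.

The map $p\mapsto f_p=t\sum_iW(p_i+\xi_i)$ is therefore $C^\infty$ into $\cG_{2,1/16}$. We have
\[
\sigma_N(V_t,p)=\tfrac12|p|^2-N^{-d}\log\cZ_N\big(\tfrac12|\xi|^2+f_p\big)\ .
\]
By (\ref{logbound}), Cauchy's estimate and the chain rule, each derivative of $\sigma_N$ in $p$ is locally bounded, uniformly in $N$. Hence $\sigma(V_t,\cdot)$ is $C^\infty$.

Take $I$ rational, $K$ an integer, and $\nu=9/8$. The set $E$ of those $t\in[0,1]$ for which $\sigma(V_t,\cdot)|_I\in\mathcal B(I,K,\nu)$ is compact. For $\omega=\omega_j$, let $W_\omega$ be the sum of the first $j$ terms of $W$. These polynomials satisfy the hypotheses of Proposition \ref{key} with $s=2$, and $9/8<5/4$.

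Since $\omega_{j+1}=\omega^8$, we have $\sup|W-W_\omega|\le2e^{-\omega^4}$. Replacing $W$ by $W_\omega$ thus changes $\sigma$ by at most $2de^{-\omega^4}\le e^{-\omega^3}$ for large $j$. By Proposition \ref{key}, $E$ has measure zero. If $\sigma(V_t,\cdot)$ is analytic near some point, then $t$ lies in one of these countably many sets.
\qed

\begin{thebibliography}{99}

\bibitem{APS} A.~Abdesselam, A.~Procacci and B.~Scoppola. Clustering bounds on $n$-point correlations for unbounded spin systems. J. Stat. Phys. 136 (2009), 405--452. arXiv:0901.4756.

\bibitem{AR} A.~Abdesselam and V.~Rivasseau. Trees, forests and jungles: a botanical garden for cluster expansions. Lecture Notes in Phys. 446, 7--36. Springer, 1995.

\bibitem{ABKM} S.~Adams, S.~Buchholz, R.~Koteck\'y and S.~M\"uller. Cauchy-Born rule from microscopic models with non-convex potentials. arXiv:1910.13564.

\bibitem{AD} S.~Armstrong and P.~Dario. Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models. arXiv:2203.14926.

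\bibitem{AW} S.~Armstrong and W.~Wu. $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model. Comm. Pure Appl. Math. 75 (2022), 349--421.

\bibitem{BL} H.~J.~Brascamp and E.~H.~Lieb. On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems. J. Funct. Anal. 22 (1976), 366--389.

\bibitem{BK} D.~Brydges and T.~Kennedy. Mayer expansions and the Hamilton-Jacobi equation. J. Stat. Phys. 48 (1987), 19--49.

\bibitem{BS} D.~Brydges and G.~Slade. A renormalisation group method. I. Gaussian integration and normed algebras. J. Stat. Phys. 159 (2015), 421--460.

\bibitem{BY} D.~Brydges and H.-T.~Yau. Grad $\phi$ perturbations of massless Gaussian fields. Comm. Math. Phys. 129 (1990), 351--392.

\bibitem{BuS} A.~Buchel and J.~P.~Sethna. Elastic theory has zero radius of convergence. Phys. Rev. Lett. 77 (1996), 1520--1523.

\bibitem{BCS} S.~Buchholz, C.~Cotar and F.~Schweiger. Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian Free Field. arXiv:2608.14526.

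\bibitem{CW} R.~Coifman and G.~Weiss. Analyse harmonique non-commutative sur certains espaces homog\`enes. Lecture Notes in Math. 242. Springer, 1971.

\bibitem{DM} R.~L.~Dobrushin and M.~R.~Martirosyan. Nonfinite perturbations of Gibbs fields. Theoret. and Math. Phys. 74 (1988), 10--20.

\bibitem{DIS} M.~Duneau, D.~Iagolnitzer and B.~Souillard. Decrease properties of truncated correlation functions and analyticity properties for classical lattices and continuous systems. Comm. Math. Phys. 31 (1973), 191--208.

\bibitem{FS} T.~Funaki and H.~Spohn. Motion by mean curvature from the Ginzburg-Landau $\nabla\phi$ interface model. Comm. Math. Phys. 185 (1997), 1--36.

\bibitem{GK} K.~Gaw\c edzki and A.~Kupiainen. Block spin renormalization group for dipole gas and $(\nabla\phi)^4$. Ann. Physics 147 (1983), 198--243.

\bibitem{Gr} R.~B.~Griffiths. Nonanalytic behavior above the critical point in a random Ising ferromagnet. Phys. Rev. Lett. 23 (1969), 17--19.

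\bibitem{HS} B.~Helffer and J.~Sj\"ostrand. On the correlation for Kac-like models in the convex case. J. Stat. Phys. 74 (1994), 349--409.

\bibitem{Is} S.~N.~Isakov. Nonanalytic features of the first order phase transition in the Ising model. Comm. Math. Phys. 95 (1984), 427--443.

\bibitem{KP} R.~Koteck\'y and D.~Preiss. Cluster expansion for abstract polymer models. Comm. Math. Phys. 103 (1986), 491--498.

\bibitem{Me} N.~G.~Meyers. An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. Ann. Scuola Norm. Sup. Pisa 17 (1963), 189--206.

\bibitem{NS} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. Comm. Math. Phys. 183 (1997), 55--84.

\bibitem{Ra} T.~Ransford. Potential theory in the complex plane. Cambridge University Press, 1995.

\bibitem{Sh} S.~Sheffield. Random surfaces. Ast\'erisque 304 (2005).

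\end{thebibliography}
\end{document}
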